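\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\B{\mathbb{B}}
\newcommand\N{\mathbb{N}}
\newcommand\Ocal{\mathcal{O}}
\newcommand\Ccal{\mathcal{C}}
\newcommand\Kcal{\mathcal{K}}
\newcommand\Vcal{\mathcal{V}}
\newcommand\Vol{\mathrm{Vol}}
\newcommand\dist{\mathrm{dist}}
\newcommand\wt{\widetilde}

\title[Complete complex hypersurfaces: foliations and optimal growth]{Complete complex hypersurfaces in the ball: foliations and optimal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth complete closed complex hypersurface in the unit ball $\B_n\subset\C^n$ $(n\ge2)$ is the zero set of a noncritical holomorphic function that is unbounded on all divergent paths of finite length. This is a case of a theorem valid in every codimension on any Stein manifold with any Riemannian metric.

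We also find the exact growth that completeness requires. For a nonincreasing function $\varphi(t)\ge 2\log(1/t)$, there is a complete closed complex hypersurface with volume $O(e^{\varphi(t)})$ in $(1-t)\B_n$ if and only if $\int_0^1\sqrt{\varphi(t)/t}\,dt=\infty$. The same condition is necessary and sufficient for the existence of a holomorphic function with $|f(z)|\le\exp\exp\varphi(1-|z|)$ whose level sets are all complete. In particular, no nonempty level set of a bounded holomorphic function is complete. These results answer two questions of Alarc\'on.

\smallskip
\noindent{\bf Keywords} complete complex submanifold, holomorphic submersion, foliation, Stein manifold, volume growth.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)} 32H02, 32A22, 32E10, 32E30, 53C12.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

In 1977 Yang \cite{Yang} asked whether a bounded complex submanifold of $\C^n$ can be complete. The first examples are due to Jones \cite{Jones}, and the first embedded ones in $\C^2$ to Alarc\'on and L\'opez \cite{AL}. Globevnik \cite{G1,G2} settled the problem for hypersurfaces in all dimensions. He found a holomorphic function on the unit ball $\B_n$, and then on any pseudoconvex domain, that is unbounded on every divergent path of finite length. All level sets of such a function are complete. Charpentier and Kosi\'nski \cite{CK2} showed that the image of every such path can even be made dense in $\C$.

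Alarc\'on \cite[Theorem 1.1]{A} proved that a level set can be prescribed. If $V$ is a union of components of a fibre of a holomorphic submersion $\B_n\to\C^q$, then $V$ is a union of leaves of a submersion foliation whose other leaves are all complete. Later, Alarc\'on and Forstneri\v c \cite{AF2} obtained submersions with complete fibres on Stein manifolds, without a prescribed leaf; see also \cite{AF1,Awild} for foliations of the ball with further properties. Two questions were left open in this development.
\begin{itemize}
\item Is every smooth complete closed complex hypersurface of $\B_n$ a level set of a holomorphic function that is unbounded on all divergent paths of finite length? (See \cite[Section 3]{A}.)
\item Is there a bounded holomorphic function on $\B_n$ whose level sets are all complete? (See \cite[Problem 3]{Asurvey}.)
\end{itemize}
We show that
\begin{quote}
\em the first question has a positive answer and the second a negative one; in fact, complete level sets force double exponential growth, at a rate which is described exactly by an integral test.
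\end{quote}

Our first result strengthens the main theorem of \cite{A}.

\begin{theorem}\label{th:fol}
Let $X$ be a connected Stein manifold with a Riemannian metric, let $h\colon X\to\C^q$ $(1\le q<\dim X)$ be a holomorphic submersion, and let $V$ be a (possibly empty) union of components of $h^{-1}(0)$. Then there is a holomorphic submersion $f\colon X\to\C^q$ with the following properties.
\begin{itemize}
\item[\rm (i)] $f$ agrees with $h$ to any given finite order on $V$ and approximates $h$ as closely as desired on any given compact set. If $h^{-1}(0)=V$, then $f^{-1}(0)=V$.
\item[\rm (ii)] Every component of a fibre of $f$ that is not contained in $V$ is complete.
\item[\rm (iii)] If $V$ is complete, then $f$ maps every divergent path of finite length in $X$ onto a dense subset of $\C^q$.
\end{itemize}
\end{theorem}

The completeness of $V$ is plainly necessary in (iii). For $X=\B_n$, properties (i) and (ii) are due to Alarc\'on \cite{A}, who also noted their extension to pseudoconvex Runge domains. On a general Stein manifold he obtained (ii) for $q=1$ with critical points allowed \cite[Theorem 5.1]{A}. The case $V=\varnothing$ is in \cite[Section 2]{AF2}. Property (iii) is new for nonempty $V$ even in the ball. By Forstneri\v c \cite[Corollary 1.2]{F2}, every smooth closed complex hypersurface of $\B_n$ is the zero set of a noncritical holomorphic function. Hence the first question is answered as follows.

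\begin{corollary}\label{co:fol}
Every smooth complete closed complex hypersurface in $\B_n$ $(n\ge2)$ is the zero set of a noncritical holomorphic function on $\B_n$ that has dense image along every divergent path of finite length.
\end{corollary}

The constructions cited above give no growth estimates. Our second main result determines how slowly these objects can grow. Given a function $\varphi$ on $(0,1]$, we say that a closed complex subvariety $V\subset\B_n$ of pure dimension $d$ has {\em volume growth} $O(e^\varphi)$ if
\[
\Vol\big(V\cap(1-t)\B_n\big)=O(e^{\varphi(t)})\quad\text{as }t\to0,
\]
where $\Vol$ is the Euclidean $2d$-dimensional volume.

\begin{theorem}\label{th:sharp}
Let $1\le q<n$, and let $\varphi\colon(0,1]\to[0,\infty)$ be a nonincreasing function with $\varphi(t)\ge2\log(1/t)$. The following are equivalent.
\begin{itemize}
\item[\rm (a)] $\displaystyle\int_0^1\sqrt{\varphi(t)/t}\;dt=+\infty$.
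\item[\rm (b)] The ball $\B_n$ contains a nonempty complete closed complex subvariety of pure codimension $q$ with volume growth $O(e^\varphi)$.
\item[\rm (c)] There is a holomorphic submersion $\B_n\to\C^q$, unbounded on every divergent path of finite length, whose zero fibre is nonempty and has volume growth $O(e^\varphi)$.
\item[\rm (d)] There is a holomorphic map $f\colon\B_n\to\C^q$, all of whose fibres are complete, such that $|f(z)|\le\exp\exp\varphi(1-|z|)$ for all $z\in\B_n$.
\end{itemize}
If they hold, then the map in {\rm (d)} can be chosen unbounded on every divergent path of finite length, and such that each of its nonempty fibres has pure codimension $q$ and volume growth $O(e^\varphi)$.
\end{theorem}

The lower bound on $\varphi$ is only a normalization, since adding $2\log(1/t)$ to $\varphi$ does not affect (a). The test does not depend on $n$ or $q$. If $\varphi(t)=t^{-1}(\log\frac1t)^{-\beta}$ near $0$, then (a) holds precisely when $\beta\le2$. For $q=1$ the obstruction applies to each level set separately, and this answers the second question.

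\begin{corollary}\label{co:bounded}
Let $f$ be a nonconstant holomorphic function on $\B_n$ $(n\ge2)$ and set $M(r)=\max_{|z|\le r}|f(z)|$. If
\[
\int_0^1\sqrt{\frac{\log^+\log^+M(r)}{1-r}}\;dr<+\infty,
\]
and in particular if $f$ is bounded, then no irreducible component of a level set of $f$ is complete.
\end{corollary}

The map that we construct for (d) may have critical points, and we have no bound on the modulus of the submersion in (c). Our last result shows that double exponential growth is also enough for submersions.

\begin{theorem}\label{th:shears}
For every $n\ge2$ there is an injective holomorphic map $\Phi=(\Phi_1,\dots,\Phi_n)\colon\B_n\to\C^n$ with Jacobian $1$ such that
\[
|\Phi(z)|\le\exp\exp\big((1-|z|)^{-3}\big)\quad\text{for all }z\in\B_n
\]
and $\Phi_1$ is unbounded on every divergent path of finite length. Hence, for each $1\le q<n$, the map $(\Phi_1,\dots,\Phi_q)$ is a submersion with complete fibres.
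\end{theorem}

By Theorem \ref{th:sharp}, the exponent $3$ cannot be replaced by any number less than $1$. We have not been able to close this gap: we do not know whether (a) suffices for the map in (d) to be a submersion.

\medskip
\noindent{\bf Method of proof.}
Theorem \ref{th:fol} is proved in Section \ref{sec:fol}. We keep the scheme of \cite{A}: a labyrinth with small pieces is chosen at each step, and the pieces near $V$ are treated differently from the others. The new point is its position. Instead of lying in a spherical shell, it surrounds the union of a compact set and a long portion of $V$. If $V$ is complete, a short path must move away from $V$ before reaching the end of that portion, and it then meets a piece on which we are free to prescribe the map.

The necessity of (a) is proved in Section \ref{sec:lower}. The gradient flow of $|z|^2/2$ on a subvariety expands volume at a fixed exponential rate. A volume bound therefore forces most trajectories to approach the sphere quickly, and this makes them short.

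The sufficiency is proved in Section \ref{sec:upper}, where Runge's theorem is replaced by an explicit lacunary series. We use a variant of the labyrinth of Alarc\'on, Globevnik, and L\'opez \cite{AGL}, whose Pythagorean length estimate goes back to Nadirashvili \cite{N}. Sums of powers of linear forms over separated sets are a classical device; see e.g.\ Wojtaszczyk \cite{W}. In Section \ref{sec:shears} we prove Theorem \ref{th:shears} by composing polynomial shears. Automorphisms were brought into this subject in \cite{AGL,AF1}, and our cone argument is modelled on the filtration for H\'enon maps \cite{FM}.

\section{Preliminaries}\label{sec:prelim}

We write $\langle\cdot,\cdot\rangle$ for the Hermitian product of $\C^n$, $\mathring A$ and $bA$ for the interior and boundary of a set $A$, and
\[
t_k=2^{-k},\qquad k\ge0.
\]
A path $[0,1)\to X$ is {\em divergent} if it eventually leaves every compact set. A closed subvariety of $X$ is {\em complete} if every divergent path contained in it has infinite length; thus the empty set is complete. The ball always carries the Euclidean metric. For a nonincreasing function $\varphi\ge0$, comparison on dyadic intervals shows that
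\begin{equation}\label{eq:dyadic}
\int_0^1\sqrt{\varphi(t)/t}\;dt=+\infty\quad\Longleftrightarrow\quad\sum_{k\ge0}\sqrt{t_k\varphi(t_k)}=+\infty.
\end{equation}

\subsection{Approximation of submersions}
Let $X$ be a Stein manifold. A {\em $q$-coframe} on $X$ is a $q$-tuple of pointwise independent continuous $(1,0)$-forms. The first part of the next result is \cite[Theorem 2.5]{F1}. The second comes from \cite{F2} and is stated in this form in \cite[Theorem 2.1]{A}.

\begin{theorem}[Forstneri\v c]\label{th:F}
Let $K\subset X$ be a compact $\Ocal(X)$-convex set, $V\subset X$ a closed complex subvariety, and $g\colon W\to\C^q$ $(1\le q<\dim X)$ a holomorphic submersion on a neighborhood $W$ of $K\cup V$. Assume that $dg$ extends to a $q$-coframe on $X$. Then $g$ is a uniform limit on $K$ of holomorphic submersions $X\to\C^q$ that agree with $g$ to any given finite order on $V$. If $g$ extends to a continuous map $X\to\C^q$ whose zero set is $V$, then these submersions can be chosen with zero set $V$.
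\end{theorem}

We shall also use the following stability property.

\begin{lemma}\label{lem:stable}
Let $V\subset X$ be a closed complex submanifold of pure codimension $q$, let $Z\subset\mathring Z'$ with $Z$ and $Z'$ compact, and let $g$ be a holomorphic submersion into $\C^q$, defined near $Z'$ and vanishing on $V$. If $\wt g$ is holomorphic near $Z'$, vanishes on $V$, and is close enough to $g$ on $Z'$, then $\wt g$ is submersive on $Z$. If moreover $g$ has no zeros on $Z\setminus V$, then neither has $\wt g$.
\end{lemma}

\begin{proof}
The first claim follows from the Cauchy estimates. Near a point of $V\cap Z$ take coordinates $(x,y)$ with $y=g$, so that $V=\{y=0\}$. On a fixed small ball the map $y\mapsto\wt g(x,y)$ is $\Ccal^1$-close to the identity, so it vanishes only at $y=0$. Finitely many such neighborhoods cover $V\cap Z$, and $|g|$ is bounded away from zero on the rest of $Z$.
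\end{proof}

\subsection{Labyrinths around a holomorphically convex set}
We need the following fact from \cite[Lemma 2.4]{AGL} and \cite[Lemma 2.3 and Remark 2.4]{A}. Given $N\ge2$ and $\ell,\eta>0$, there is a compact set $\Gamma\subset2\B_N\setminus\overline\B_N$, with finitely many components, all of diameter less than $\eta$, such that $\overline\B_N\cup\Gamma$ is polynomially convex and every path from $\overline\B_N$ to $\C^N\setminus2\B_N$ that misses $\Gamma$ has length greater than $\ell$. We pull $\Gamma$ back by an embedding, as in \cite{G2}; compare also \cite{CK1}.

\begin{lemma}\label{lem:around}
Let $X$ be a connected Stein manifold with a Riemannian metric, $A\subset X$ a compact $\Ocal(X)$-convex set, $U\Subset X$ an open neighborhood of $A$, and $\ell>0$. There is a compact set $A'\subset U$, containing $A$ in its interior, with the following property. For every $\eta>0$ there is a set $L\subset U\setminus A'$ such that
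\begin{itemize}
\item $L$ is a finite union of disjoint compact sets (its {\em pieces}) of diameter less than $\eta$,
\item $A'\cup L$ is $\Ocal(X)$-convex, and
\item every path in $\overline U$ from $A$ to $bU$ of length at most $\ell$ meets $L$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a proper holomorphic embedding $\psi$ of $X$ into a Euclidean space, scaled so that $|\psi|<1/2$ on $A$. Since $A$ is $\Ocal(X)$-convex and $bU$ is compact, there is a holomorphic map $G$ from $X$ to a Euclidean space with $|G|<1/2$ on $A$ and $|G|>2$ on $bU$. Then $F=(\psi,G)\colon X\to\C^N$ is a proper embedding with $|F|<1$ on $A$. Set $A'=U\cap F^{-1}(\overline\B_N)$.

Choose $\Gamma$ as above for the length $\ell\max_{\overline U}|dF|$, and set $L=U\cap F^{-1}(\Gamma)$. The third condition is clear. The first holds if the components of $\Gamma$ are small enough, because the inverse of $F|_{\overline U}$ is uniformly continuous. Finally, $F^{-1}(\overline\B_N\cup\Gamma)$ is compact, $\Ocal(X)$-convex, and disjoint from $bU$. Its open and closed subset $A'\cup L$ is therefore $\Ocal(X)$-convex by the Oka--Weil theorem.
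\end{proof}

\subsection{Labyrinths of spherical caps}\label{ss:caps}
For nonzero $z,w\in\C^n$ $(n\ge2)$ set
\[
\delta(z,w)=\sqrt{1-\frac{|\langle z,w\rangle|^2}{|z|^2|w|^2}}.
\]
This is the sine of the Fubini--Study distance, and hence a metric on $\mathbb{CP}^{n-1}$. A ball of radius $a\le1$ has normalized volume $a^{2n-2}$. If a path in $\{|z|\ge1/2\}$ joins $z$ to $w$, then its length is at least $\delta(z,w)/2$.

\begin{lemma}\label{lem:net}
There is an integer $\kappa=\kappa(n)$ such that for every $0<a<1/4$ there is a set $P=P^1\sqcup\dots\sqcup P^\kappa$ of at most $\kappa a^{2-2n}$ unit vectors in $\C^n$ with these properties.
\begin{itemize}
\item[\rm (P1)] Every $z\ne0$ satisfies $\delta(z,p)\le a/2$ for some $p\in P$.
\item[\rm (P2)] Distinct points $p,p'$ of the same set $P^i$ satisfy $\delta(p,p')\ge4a$.
\item[\rm (P3)] There is a set $\Vcal$ of at most $\kappa a^{-2}$ unit vectors in $\C^2\times\{0\}$ such that every $p\in P$ is orthogonal to some $v\in\Vcal$.
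\end{itemize}
\end{lemma}

\begin{proof}
Let $\Vcal$ represent a maximal $a/4$-separated subset of the projective line of $\C^2\times\{0\}$. A unit vector $z$ is orthogonal to some unit vector of $\C^2\times\{0\}$. Hence $|\langle z,v\rangle|\le a/4$ for some $v\in\Vcal$, which means that $z$ lies within $\delta$-distance $a/4$ of $v^\perp$. Let $P$ be a maximal $a/4$-separated set of unit vectors in $\bigcup_{v\in\Vcal}v^\perp$. Then (P1) holds. Comparison of volumes gives the bounds on $\#\Vcal$ and $\#P$, and it bounds, in terms of $n$, the number of points of $P$ within distance $4a$ of a given one. A greedy colouring then gives (P2).
\end{proof}

Given integers $m\ge k\ge1$, we set
\[
J=\kappa m,\qquad a^2=\frac{t_k}{16J},\qquad \rho_j=(1-t_k)e^{4ja^2}\quad(0\le j\le J).
\]
Then $a^2\le1/32$ and $1/2\le\rho_0<\dots<\rho_J<1-t_{k+1}$. Take $P$ from Lemma \ref{lem:net} and write $P_j=P^i$ when $j\equiv i \pmod\kappa$. For $1\le j\le J$ and $p\in P_j$ define a cap and a linear form by
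\[
T_{j,p}=\{z\colon|z|=\rho_j,\ \delta(z,p)\le a\},\qquad \mu_{j,p}(z)=\frac{e^{2a^2}}{\rho_j}\langle z,p\rangle.
\]
Let $L(k,m)$ be the union of these caps. Their number $\nu$ is at most $J\kappa a^{2-2n}$. From (P2) and the inequalities $\sqrt{1-a^2}\ge e^{-a^2}$ and $\sqrt{1-9a^2}\le e^{-4a^2}$ we obtain:
\begin{itemize}
\item[\rm (L1)] $|\mu_{j,p}|\ge e^{a^2}$ on $T_{j,p}$.
\item[\rm (L2)] $|\mu_{j,p}|\le e^{-2a^2}$ on $\rho_{j-1}\overline\B_n$ and on $T_{j,p'}$ for all $p'\in P_j\setminus\{p\}$.
\item[\rm (L3)] $|\mu_{j,p}(z)|\le2|z|$ on $\C^n$, and $|\mu_{j,p}(z)|\le e^{6(l-j)a^2}$ if $|z|=\rho_l$ with $l>j$.
\end{itemize}

\begin{lemma}\label{lem:caps}
Let $\Kcal\subset\N$, and let $m_k\ge k$ $(k\in\Kcal)$ be integers with $\sum_{k\in\Kcal}\sqrt{m_kt_k}=+\infty$. Then every divergent path of finite length in $\B_n$ meets $L(k,m_k)$ for infinitely many $k\in\Kcal$.
\end{lemma}

\begin{proof}
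Consider a path that goes from $|z|=\rho_0$ to $|z|=\rho_J$ and misses $L(k,m)$. It has $m$ nonoverlapping subpaths crossing the shells $\rho_{i\kappa}\le|z|\le\rho_{(i+1)\kappa}$, $0\le i<m$, and contained in them. By (P1), the initial point of the $i$-th subpath is within $\delta$-distance $a/2$ of some $p\in P_j$ with $i\kappa<j\le(i+1)\kappa$. This subpath meets the sphere $|z|=\rho_j$ at a point with $\delta(z,p)>a$, so its length is at least $a/4$. The whole path therefore has length at least $ma/4=\sqrt{mt_k/\kappa}/16$. A divergent path crosses these disjoint shells for all large $k$, and the lemma follows by summation.
\end{proof}

\section{Proof of Theorem \ref{th:fol}}\label{sec:fol}

Let $X$, $q$, and $V$ be as in the theorem, and fix the order of interpolation. Since $V$ is a closed submanifold of pure codimension $q$, it is a union of components of the zero fibre of any holomorphic submersion $X\to\C^q$ that vanishes on it. The next lemma is the inductive step.

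\begin{lemma}\label{lem:step}
Let $h\colon X\to\C^q$ be a holomorphic submersion vanishing on $V$, let $K\subset X$ be a compact $\Ocal(X)$-convex set, and let $\ell,\epsilon>0$ and $c\in\C^q\setminus\{0\}$. There are a holomorphic submersion $\wt h\colon X\to\C^q$ and compact sets $L',L''\subset X\setminus K$ satisfying the following conditions, where $L=L'\cup L''$.
\begin{itemize}
\item[\rm (1)] $|\wt h-h|<\epsilon$ on $K$, and $\wt h$ agrees with $h$ to the given order on $V$. If $h^{-1}(0)=V$, then $\wt h^{-1}(0)=V$.
\item[\rm (2)] $|\wt h|<\epsilon$ on $L'$, $|\wt h-c|<\epsilon$ on $L''$, and $\wt h$ has no zeros on $L\setminus V$.
\item[\rm (3)] Every divergent path of length at most $\ell$ that starts in $K$ meets $L$. If $V$ is complete, then it meets $L''$.
\end{itemize}
\end{lemma}

\begin{proof}
{\em The labyrinth.} Choose a compact $\Ocal(X)$-convex set $K'$ with $K\subset\mathring K'$. If $V$ is complete, then the set of points of $V$ at intrinsic distance at most $\ell$ from $V\cap K$ is compact by the Hopf--Rinow theorem, and we require that it lie in $\mathring K'$ too. The compact set
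\[
A=K\cup(V\cap K')
\]
is $\Ocal(X)$-convex. Indeed, its hull lies in $K'$. If $x\in K'\setminus A$, choose $u_1,u_2\in\Ocal(X)$ with $u_1(x)=u_2(x)=1$, $u_1|_V=0$, and $|u_2|<1$ on $K$. Then $u_1u_2^N$ separates $x$ from $A$ for large $N$.

Let $U\Subset X$ be an open neighborhood of $A$. If $V$ is complete, we choose $U$ so small that
\begin{equation}\label{eq:trap}
\text{every path in $\overline U$ of length at most $\ell$ starting in $K$ stays in $K'$.}
\end{equation}
This is possible. Otherwise there would be paths of length at most $\ell$ from $K$ to $bK'$ in arbitrarily small neighborhoods of $A$. By the Arzel\`a--Ascoli theorem there would be such a path in $A$ itself. After its last visit to $K$ it would run in $V$ from $V\cap K$ to $bK'$, contrary to the choice of $K'$.

Let $A'$ be given by Lemma \ref{lem:around} for $A$, $U$, and $\ell$. The set $K'\setminus\mathring A'$ is compact and disjoint from $V$, and so is $\overline U\cap h^{-1}(0)\setminus V$. Hence, for small $\eta>0$, the following hold.
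\begin{itemize}
\item[\rm (A)] Every ball of radius $\eta$ centered in $\overline U$ is contractible.
\item[\rm (B)] $0<|h(x)|<\epsilon$ for all $x\in\overline U\setminus V$ with $\dist(x,V)\le2\eta$.
\item[\rm (C)] $\dist(x,V)>2\eta$ for all $x\in K'\setminus\mathring A'$.
\end{itemize}
Let $L$ be the labyrinth furnished by Lemma \ref{lem:around} for this $\eta$. Let $L'$ be the union of its pieces at distance at most $\eta$ from $V$, and $L''$ the union of the other pieces. By (C), every piece that meets $K'$ lies in $L''$.

A path as in (3) leaves $U$, and it meets $L$ before it first reaches $bU$. If $V$ is complete, this happens within $K'$ by \eqref{eq:trap}, hence in $L''$. This proves (3).

\smallskip
{\em The submersion.} By (A), each piece $T$ of $L''$ lies in a contractible open ball $B_T$ disjoint from $V$. Choose open neighborhoods $W_T\Subset B_T$ of these pieces, disjoint from one another and from $A'\cup L'$. Choose a continuous function $\chi\colon X\to[0,1]$ with compact support in $\bigcup_TW_T$ that equals $1$ on an open neighborhood $W_1$ of $L''$. Take $\tau>0$ such that $\tau|h|<\min\{\epsilon,|c|\}$ on $\bigcup_TW_T$, and define
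\[
g=h\ \text{ on }X\setminus\operatorname{supp}\chi,\qquad g=c+\tau h\ \text{ on }W_1.
\]
This is a holomorphic submersion on a neighborhood $W$ of $V\cup A'\cup L$. Its differential extends to the $q$-coframe $(1-\chi+\tau\chi)\,dh$ on $X$. By (B) and the choice of $\tau$, the map $g$ satisfies condition (2).

Suppose that $h^{-1}(0)=V$. Then $h$ and $c+\tau h$ both map $W_T$ into the connected space $\C^q\setminus\{0\}$, and both are homotopic to a constant there; for $h$ this follows from the contractibility of $B_T$. Let $H_s\colon W_T\to\C^q\setminus\{0\}$ be a homotopy with $H_0=h$ and $H_1=c+\tau h$. The formula $x\mapsto H_{\chi(x)}(x)$ on each $W_T$ extends $g$ to a continuous map on $X$ with zero set $V$.

We now apply Theorem \ref{th:F} to $g$, the submanifold $V$, and a compact $\Ocal(X)$-convex neighborhood of $A'\cup L$ in $W$. If the approximation is close enough, the resulting submersion $\wt h$ satisfies (1) and, by Lemma \ref{lem:stable}, also (2).
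\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fol}]
Choose a sequence $c_j\in\C^q\setminus\{0\}$ that clusters at every point of $\C^q$. Set $f_0=h$, let $K_1$ be a compact $\Ocal(X)$-convex set containing the given compact set, and let $\epsilon_1>0$ be small.

For $j\ge1$, apply Lemma \ref{lem:step} to $f_{j-1}$, $K_j$, $\ell=j$, $\epsilon_j$, and $c_j$. Call the result $f_j$ and $L_j=L_j'\cup L_j''$. Then choose a compact $\Ocal(X)$-convex set $K_{j+1}$ containing $K_j\cup L_j$ in its interior, in such a way that these sets exhaust $X$. By Lemma \ref{lem:stable} we can choose $0<\epsilon_{j+1}<\epsilon_j/2$ with the following property. Every holomorphic map $X\to\C^q$ that vanishes on $V$ and is $2\epsilon_{j+1}$-close to $f_j$ on $K_{j+1}$ is submersive on $K_j$, has no zeros on $L_j\setminus V$, and, if $h^{-1}(0)=V$, has no zeros on $K_j\setminus V$.

The limit $f=\lim_jf_j$ exists, and $|f-f_j|<2\epsilon_{j+1}$ on $K_{j+1}$ for all $j\ge0$. Hence $f$ is a holomorphic submersion satisfying (i), and for all $j\ge1$ we have
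\begin{equation}\label{eq:final}
|f|<2\epsilon_j\ \text{ on }L_j',\qquad|f-c_j|<2\epsilon_j\ \text{ on }L_j'',\qquad f\ne0\ \text{ on }L_j\setminus V.
\end{equation}

Let $\gamma$ be a divergent path of finite length. By (3), it meets $L_j$ for all large $j$. By the last condition in \eqref{eq:final}, it cannot lie in $f^{-1}(0)\setminus V$. Nor can it lie in $f^{-1}(c)$ with $c\ne0$, as we see by taking a large $j$ with $|c_j|>|c|+1$ and $2\epsilon_j<\min\{1,|c|\}$. This proves (ii). If $V$ is complete, then $\gamma$ meets $L_j''$ for all large $j$, and (iii) follows from \eqref{eq:final} and the choice of the points $c_j$.
\end{proof}

\section{The volume of complete subvarieties}\label{sec:lower}

We use the following standard results, for which we refer to \cite[Chapter III]{D}: Lelong's upper and lower bounds for the volume of a subvariety in small balls, the Lelong--Poincar\'e formula, and the Chern--Levine--Nirenberg inequality.

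\begin{proposition}\label{pro:flow}
Let $V\subset\B_n$ be a nonempty closed complex subvariety of pure dimension $d\ge1$, and set $v_k=\Vol(V\cap(1-t_k)\B_n)$. If
\[
\sum_{k\ge1}\sqrt{t_k\log^+v_k}<+\infty,
\]
then $V$ is not complete.
\end{proposition}

\begin{proof}
Let $\xi$ be the gradient of $|z|^2/2$ on the regular part $V_{\rm reg}$, that is, the tangential component of the position vector. Then $|\xi|<1$. Since $V_{\rm reg}$ is minimal, $\operatorname{div}\xi=2d$. Let $\Theta_s$ be the local flow of $\xi$ on $V_{\rm reg}$. On its domain, $\Theta_s$ is injective and multiplies volume by $e^{2ds}$. Along each trajectory we have
\begin{equation}\label{eq:energy}
\frac{d}{ds}\,\frac{|\Theta_s(x)|^2}2=|\xi(\Theta_s(x))|^2.
\end{equation}

Fix a compact set $E\subset V_{\rm reg}$ of positive volume and an integer $k_0$ with $E\subset(1-t_{k_0})\B_n$. For $x\in E$ and $k\ge k_0$, let $\sigma_k(x)$ be the supremum of the times $s\ge0$ for which $\Theta_s(x)$ is defined and lies in $(1-t_k)\B_n$. The map $\Theta_s$ sends $\{\sigma_k>s\}$ into $V\cap(1-t_k)\B_n$, so
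\[
\Vol\{x\in E\colon\sigma_k(x)>s\}\le\min\{\Vol(E),\,v_ke^{-2ds}\}.
\]
Integrating in $s$ gives
\begin{equation}\label{eq:time}
\int_E\sigma_k\le C(1+\log^+v_k),
\end{equation}
with $C$ independent of $k$. In particular, all the $\sigma_k$ are finite almost everywhere.

We claim that almost no trajectory from $E$ converges in finite time to a singular point of $V$. Fix $r<1$ and $T>0$, set $S=V_{\rm sing}\cap r\overline\B_n$, and let $S_\epsilon$ be the set of points of $V_{\rm reg}$ at distance less than $\epsilon$ from $S$. Since $\dim V_{\rm sing}\le d-1$, the set $S$ is covered by $O(\epsilon^{2-2d})$ balls of radius $\epsilon$. The volume of $V$ in each doubled ball is $O(\epsilon^{2d})$. Thus $\Vol(S_\epsilon)=O(\epsilon^2)$. As the flow expands volume, the integral over $E$ of the time spent in $S_\epsilon$ during $[0,T]$ is at most $T\,\Vol(S_\epsilon)$. On the other hand, if $\epsilon<\dist(E,S)$, then a trajectory from $E$ that converges to a point of $S$ by time $T$ spends at least time $\epsilon$ in $S_\epsilon$, because $|\xi|<1$. The initial points of these trajectories therefore have outer measure $O(\epsilon)$ for every small $\epsilon$. This proves the claim.

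Consequently, for almost every $x\in E$ and every $k\ge k_0$, the trajectory of $x$ reaches the sphere $|z|=1-t_k$ at time $\sigma_k(x)$. In particular, it is divergent. Let $\ell_k(x)$ be its length between the times $\sigma_{k-1}(x)$ and $\sigma_k(x)$. By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
\[
\ell_k^2\le(\sigma_k-\sigma_{k-1})\int_{\sigma_{k-1}}^{\sigma_k}|\xi|^2\,ds\le\sigma_k\,t_k.
\]
Together with \eqref{eq:time}, this gives
\[
\int_E\sum_{k>k_0}\ell_k\le\sum_{k>k_0}\sqrt{C\,\Vol(E)\,t_k(1+\log^+v_k)}<+\infty.
\]
Hence almost every trajectory from $E$ is a divergent path of finite length in $V$.
\end{proof}

We next compare the growth of a map with the volume of its fibres. For a holomorphic map $F$ on $\B_n$, write $m_F(t)=1+\log^+\sup_{(1-t)\B_n}|F|$.

\begin{lemma}\label{lem:volume}
{\rm (i)} Let $\Pi\subset\C^n$ be an affine subspace of dimension at least $2$, and let $F\in\Ocal(\B_n)$ be nonconstant on $\Pi\cap\B_n$. For every $c\in\C$,
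\[
\Vol\big(F^{-1}(c)\cap\Pi\cap(1-t)\B_n\big)=O\big(m_F(t/2)/t\big)\quad\text{as }t\to0.
\]
{\rm (ii)} Let $F\colon\B_n\to\C^q$ $(1\le q<n)$ be holomorphic. For almost every $c\in\C^q$,
\[
\Vol\big(F^{-1}(c)\cap(1-t_k)\B_n\big)=O\big(k^2\,t_k^{-2q}\,m_F(t_{k+1})^q\big)\quad\text{as }k\to\infty.
\]
\end{lemma}

\begin{proof}
(i) For small $t$, the sets $\Pi\cap(1-t)\B_n$ and $\Pi\cap(1-t/2)\B_n$ are concentric balls of radii $r$ and $r'\ge r+t/2$, with $r$ bounded away from zero. By Jensen's formula, the Riesz mass of $\log|F-c|$ in the smaller ball is at most $C/t$ times the difference of its means over the two spheres. These means increase with the radius, so the difference is $O(m_F(t/2))$. By the Lelong--Poincar\'e formula, the mass dominates a fixed multiple of the volume.

(ii) The function $u=\log(1+|F|^2)$ is plurisubharmonic, and $0\le u\le2m_F(t/2)$ on $(1-t/2)\B_n$. Cover $(1-t)\B_n$ by $O(t^{-2n})$ balls of radius $t/4$ centered in it. The Chern--Levine--Nirenberg inequality, rescaled to each of these balls and its double, gives
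\[
\int_{(1-t)\B_n}(dd^cu)^q\wedge(dd^c|z|^2)^{n-q}\le C\,t^{-2n}\,t^{2(n-q)}\,m_F(t/2)^q.
\]
By integration along the fibres, the left side is a constant multiple of the integral of $c\mapsto\Vol(F^{-1}(c)\cap(1-t)\B_n)$ against the Fubini--Study volume form of $\C^q$. Take $t=t_k$, divide by $k^2t_k^{-2q}m_F(t_{k+1})^q$, and sum over $k$. The resulting series of functions of $c$ is integrable, so its terms are bounded for almost every $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:bounded}]
Let $V$ be an irreducible component of a level set of $f$. By Lemma \ref{lem:volume}\,(i), $\log^+v_k\le Ck+\log^+\log^+M(1-t_{k+1})$. The conclusion follows from \eqref{eq:dyadic} and Proposition \ref{pro:flow}.
\end{proof}

\section{Proof of Theorem \ref{th:sharp}}\label{sec:upper}

The main point in the construction is that $m$ layers of the labyrinth add only $O(m)$ to $\log\log|f|$.

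\begin{lemma}\label{lem:poly}
There is a constant $C_0=C_0(n)>0$ such that for all integers $m\ge k\ge1$ and all $\Lambda\ge1$ there is a polynomial $u$ on $\C^n$ with
\[
|u|\le e^{-\Lambda}\text{ on }(1-t_k)\overline\B_n,\qquad|u|\ge e^{\Lambda}\text{ on }L(k,m),\qquad\log|u|\le\Lambda e^{C_0m}\text{ on }\B_n.
\]
\end{lemma}

\begin{proof}
In the notation of Subsection \ref{ss:caps}, set
\[
D=\lceil a^{-2}(\Lambda+\log(2\nu))\rceil,\qquad D_j=12^jD,\qquad u=\sum_{j=1}^J\sum_{p\in P_j}\mu_{j,p}^{D_j}.
\]
Then $e^{a^2D}\ge2\nu e^\Lambda$. On $(1-t_k)\overline\B_n=\rho_0\overline\B_n$, property (L2) gives $|u|\le\nu e^{-2a^2D}\le e^{-\Lambda}$.

Consider a cap $T_{l,p}$ and put $Y=e^{a^2D_l/2}\ge2\nu e^\Lambda$. On this cap the term $\mu_{l,p}^{D_l}$ has modulus at least $Y^2$, by (L1). Every other term with $j\ge l$ has modulus at most $1$, by (L2). Every term with $j<l$ has modulus at most $\exp(6(l-j)a^2D_j)\le Y$, by (L3) and the inequality $12(l-j)\le12^{l-j}$. Hence $|u|\ge Y(Y-\nu)\ge e^\Lambda$ on $T_{l,p}$.

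On $\B_n$, property (L3) gives $\log|u|\le\log\nu+12^JD$. Since $k\le m$, each of the numbers $12^J$, $a^{-2}=16\kappa m2^k$, and $\nu$ is at most $e^{Cm}$ with $C=C(n)$. This proves the last estimate.
\end{proof}

\begin{proposition}\label{pro:series}
Let $\psi\colon(0,1]\to[0,\infty)$ be nonincreasing, with $\int_0^1\sqrt{\psi(t)/t}\,dt=+\infty$. There is a function $g\in\Ocal(\B_n)$, unbounded on every divergent path of finite length, such that $|g(z)|\le\exp\exp\psi(1-|z|)$ on $\B_n$.
\end{proposition}

\begin{proof}
For $k\ge1$ put
\[
\Delta_k=\psi(t_k)-\psi(t_{k-1}),\qquad m_k=\Big\lfloor\frac{\Delta_k}{C_0+2}\Big\rfloor,\qquad\Kcal=\{k\colon m_k\ge k\}.
\]
Since $\sqrt{\psi(t_k)}\le\sqrt{\psi(1)}+\sum_{i=1}^k\sqrt{\Delta_i}$ and $\sum_{k\ge i}\sqrt{t_k}\le4\sqrt{t_i}$, we have
\[
\sum_{k\ge0}\sqrt{t_k\psi(t_k)}\le4\sqrt{\psi(1)}+4\sum_{i\ge1}\sqrt{t_i\Delta_i}.
\]
The left side is infinite by \eqref{eq:dyadic}. Rounding down and discarding the indices outside $\Kcal$ only remove a convergent series, because $\sum_k\sqrt{kt_k}<\infty$. Therefore
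\begin{equation}\label{eq:div}
\sum_{k\in\Kcal}\sqrt{m_kt_k}=+\infty.
\end{equation}

We define polynomials $u_k$ inductively, writing $M_0=0$ and $M_k=\sum_{i=1}^k\sup_{\B_n}|u_i|$. If $k\notin\Kcal$, let $u_k=0$. If $k\in\Kcal$, let $u_k$ be given by Lemma \ref{lem:poly} with $m=m_k$ and
\[
\Lambda=\Lambda_k=k+\log(1+M_{k-1}).
\]
On $(1-t_{k+1})\overline\B_n$ we have $\sum_{i>k}|u_i|\le\sum_{i>k}e^{-i}<1$. Hence $g=\sum_{k\ge1}u_k$ is holomorphic on $\B_n$. For $k\in\Kcal$ it satisfies
\[
|g|\ge e^{\Lambda_k}-M_{k-1}-1\ge e^k-1\quad\text{on }L(k,m_k).
\]
By \eqref{eq:div} and Lemma \ref{lem:caps}, $g$ is unbounded on every divergent path of finite length.

To estimate the growth, set $y_k=1+\log(1+M_k)$. For $k\in\Kcal$ we have $\Lambda_k\le ky_{k-1}\le m_ky_{k-1}$, and so
\[
y_k\le y_{k-1}+1+\Lambda_ke^{C_0m_k}\le3m_ke^{C_0m_k}y_{k-1}\le e^{(C_0+2)m_k}y_{k-1}\le e^{\Delta_k}y_{k-1}.
\]
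For $k\notin\Kcal$ we have $y_k=y_{k-1}$. Since $y_0=1$, it follows that $y_k\le e^{\psi(t_k)}$ for all $k\ge0$. Thus, if $t_{k+1}<1-|z|\le t_k$, then
\[
|g(z)|\le M_k+1\le e^{y_k}\le\exp\exp\psi(1-|z|).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Clearly (c) implies (b). By Proposition \ref{pro:flow} and \eqref{eq:dyadic}, (b) implies (a).

{\em (d) implies (a).} The map $f$ is nonconstant, since $\B_n$ is not complete. Let $q'\ge1$ be the maximal rank of $df$. Let $F\colon\B_n\to\C^{q'}$ consist of $q'$ components of $f$ and have rank $q'$ somewhere. The image of $F$ has nonempty interior, so it contains a regular value $c$ for which Lemma \ref{lem:volume}\,(ii) holds. Along $V=F^{-1}(c)$ we have $\ker df=\ker dF$. Hence $f$ is locally constant on $V$, and $V$ is complete. On the other hand, $\log^+v_k\le Ck+q\varphi(t_{k+1})$. Proposition \ref{pro:flow} and \eqref{eq:dyadic} now give (a).

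{\em (a) implies (d) and the final assertion.} Let $g$ be given by Proposition \ref{pro:series} for the function $\psi(t)=\frac12\varphi(\min\{2t,1\})\le\varphi(t)$, and set
\[
f=(z_1,\dots,z_{q-1},g/2).
\]
This map satisfies the bound in (d). It is unbounded on every divergent path of finite length, so its fibres are complete. Each fibre is a level set of $g$ on an affine slice of $\B_n$ of dimension $n-q+1\ge2$. The function $g$ is nonconstant on the slice, because the slice contains divergent segments. So every nonempty fibre has pure codimension $q$. Since $m_g(t/2)\le1+e^{\varphi(t)/2}$ and $1/t\le e^{\varphi(t)/2}$, Lemma \ref{lem:volume}\,(i) shows that it has volume growth $O(e^\varphi)$.

{\em (a) implies (c).} Identify $\B_{n-q+1}$ with the slice $\{z_1=\dots=z_{q-1}=0\}$ of $\B_n$. By Sard's theorem, $g$ has a nonempty smooth level set $V$ on this slice. We have just seen that $V$ is complete and has volume growth $O(e^\varphi)$. By \cite[Corollary 1.2]{F2}, it is the zero set of a noncritical function $h_0\in\Ocal(\B_{n-q+1})$. Then
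\[
h(z)=\big(z_1,\dots,z_{q-1},h_0(z_q,\dots,z_n)\big)
\]
is a holomorphic submersion on $\B_n$ with $h^{-1}(0)=V$. Theorem \ref{th:fol} applied to $h$ gives (c).
\end{proof}

\section{Proof of Theorem \ref{th:shears}}\label{sec:shears}

We use the labyrinths $L(k,m_k)$ with $m_k=\lfloor2^k/k^2\rfloor$ for $k\ge k_0$, where $k_0=k_0(n)$ is large enough for the estimates below. They satisfy the hypotheses of Lemma \ref{lem:caps}. Write $a_k$ and $\nu_k$ for the corresponding numbers $a$ and $\nu$. Then
\begin{equation}\label{eq:ak}
a_k^2\ge\frac{k^2\,4^{-k}}{16\kappa},\qquad\nu_k\le e^{Ck}.
\end{equation}
Here and below, $C$ denotes constants that depend only on $n$, and not on $k_0$.

\subsection{The shears}
For each pair $(k,j)$, use (P3) to split $P_j$ into at most $\kappa a_k^{-2}$ groups, each orthogonal to a unit vector of $\C^2\times\{0\}$. List all the groups in lexicographic order of $(k,j)$, and insert before each of them an empty group with the same label $(k,j)$. We obtain groups $G_1,G_2,\dots$ with labels $(k(i),j(i))$, and unit vectors $v_i\in\C^2\times\{0\}$ orthogonal to $G_i$. The number of indices $i$ with $k(i)\le k$ is at most $C8^k/k^4$.

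Set $v_0=(0,1,0,\dots,0)$. For any two points of $\mathbb{CP}^1$ there is a third at $\delta$-distance at least $1/2$ from both. We may therefore choose the vectors attached to the empty groups so that $\delta(v_i,v_{i-1})\ge1/2$ for all $i\ge1$. Let $e_i\in\C^2\times\{0\}$ be a unit vector orthogonal to $v_i$, with $e_0=(1,0,\dots,0)$. Then
\begin{equation}\label{eq:angle}
|\langle v_i,e_{i-1}\rangle|\ge1/2\quad\text{for all }i\ge1.
\end{equation}
For $(k,j)=(k(i),j(i))$ and $D=8^k$, define
\[
s_i(w)=\sum_{p\in G_i}\mu_{j,p}(w)^D+\Big(\frac{\langle w,e_i\rangle}2\Big)^{2D},\qquad\Psi_i(w)=w+s_i(w)v_i.
\]
The polynomial $s_i$ is invariant under translations along $v_i$. Hence $\Psi_i$ is an automorphism of $\C^n$ with Jacobian $1$. By (L3) and \eqref{eq:ak},
\begin{equation}\label{eq:sum}
\sum_{p\in G_i}|\mu_{j,p}(w)|^D\le(4|w|)^D.
\end{equation}
We shall obtain $\Phi$ as a limit of the maps $\Phi^N=\Psi_1\circ\dots\circ\Psi_N$.

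\subsection{The later shears are close to the identity}
Put $\eta_k=\exp(-2^k)$. For $k\ge k_0$ we have
\begin{equation}\label{eq:eta}
\sum_{l\colon k(l)\ge k}\eta_{k(l)}\le a_k^2/8.
\end{equation}
Let $i$ have the label $(k,j)$, and let $Z_i$ be the union of $\rho_{j-1}\overline\B_n$ and the caps $T_{j,p}$ with $p\in P_j\setminus G_i$. Suppose that $z\in Z_i$ and $|w-z|\le a_k^2/8$. Then $|w|<1$, and (L2) and (L3) give
\[
|\mu_{j,p}(w)|\le e^{-2a_k^2}+a_k^2/4\le e^{-a_k^2}\quad\text{for all }p\in G_i.
\]
By \eqref{eq:ak}, it follows that $|s_i(w)|\le\nu_ke^{-Da_k^2}+4^{-D}\le\eta_k$. Using \eqref{eq:eta} and a downward induction starting from $N$, we conclude that
\begin{equation}\label{eq:tail}
|\Psi_{i+1}\circ\dots\circ\Psi_N(z)-z|\le\sum_{l>i}\eta_{k(l)}\quad\text{whenever }z\in\bigcap_{l>i}Z_l\text{ and }N>i\ge0.
\end{equation}

\subsection{Growth}
If $|z|\le1-t_{k_0}$, then \eqref{eq:tail} with $i=0$ gives $|\Phi^N(z)|<1$. Now let $t_{k+1}\le1-|z|\le t_k$ with $k\ge k_0$, and let $i$ be the last index with $k(i)\le k$. Then $z\in Z_l$ for all $l>i$. By \eqref{eq:eta} and \eqref{eq:tail}, the shears with indices greater than $i$ keep $z$ in $\B_n$. By \eqref{eq:sum}, each $\Psi_l$ with $l\le i$ maps the ball of radius $R\ge4$ into the ball of radius $R^{3\cdot8^k}$. Since $i\le C8^k/k^4$, we obtain for all $N$ that
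\[
\log^+\log^+|\Phi^N(z)|\le1+i\log(3\cdot8^k)\le8^k\le(1-|z|)^{-3}.
\]
By Montel's theorem, a subsequence of $\Phi^N$ converges locally uniformly on $\B_n$ to a holomorphic map $\Phi$ satisfying the required bound. This map has Jacobian $1$, so it is injective by Hurwitz's theorem.

\subsection{The first component is large on the caps}
Consider the truncated cones
\[
\Ccal_i=\{w\in\C^n\colon|w|\ge1000,\ |\langle w,e_i\rangle|\ge|w|/4\},\qquad i\ge0.
\]
Suppose that $s=|s_i(w)|$ satisfies $s\ge\max\{10|w|,2000\}$. Then $0.9s\le|\Psi_i(w)|\le1.1s$, and $|\langle\Psi_i(w),e_{i-1}\rangle|\ge0.4s$ by \eqref{eq:angle}. Hence $\Psi_i(w)\in\Ccal_{i-1}$. This applies to every $w\in\Ccal_i$, since \eqref{eq:sum} gives
\[
|s_i(w)|\ge(|w|^2/64)^D-(4|w|)^D\ge10|w|
\]
there. Thus $\Psi_i$ maps $\Ccal_i$ into $\Ccal_{i-1}$ without decreasing the norm.

Let $z\in L(k,m_k)$, say $z\in T_{j,p}$ with $p\in G_i$ and $(k(i),j(i))=(k,j)$. Then $z\in Z_l$ for all $l>i$. For $N>i$, the point $w=\Psi_{i+1}\circ\dots\circ\Psi_N(z)$ satisfies $|w-z|\le a_k^2/8$, by \eqref{eq:eta} and \eqref{eq:tail}. Hence $|w|<1$, and (L1)--(L3) give
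\[
|\mu_{j,p}(w)|\ge e^{a_k^2/2},\qquad|\mu_{j,p'}(w)|\le e^{-a_k^2}\quad\text{for }p'\in G_i\setminus\{p\}.
\]
It follows that $|s_i(w)|\ge e^{Da_k^2/2}-1\ge\max\{2000,\,5\cdot2^k\}$. Therefore $\Psi_i(w)\in\Ccal_{i-1}$. Applying $\Psi_{i-1},\dots,\Psi_1$ in turn, we find that $\Phi^N(z)\in\Ccal_0$ and $|\Phi^N(z)|\ge4\cdot2^k$. In the limit,
\[
|\Phi_1|\ge2^k\quad\text{on }L(k,m_k),\quad k\ge k_0.
\]
By Lemma \ref{lem:caps}, $\Phi_1$ is unbounded on every divergent path of finite length. This proves Theorem \ref{th:shears}.\qed

\end{document}
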